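# An asymptotic formula for the number of Hamilton cycles and perfect matchings in dense hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $1+O(n^{-c})$, the number of tight Hamilton cycles in every $r$-graph of minimum codegree at least $(1/2+\gamma)n$. The same theorem counts powers of Hamilton cycles above the Pósa–Seymour threshold, and perfect matchings and factors above every Dirac threshold. The best previous general estimates had error factors $\exp(o(n))$ or worse. We also answer Yuster's question on quasi-random graphs, and prove that the excess over expectation that he studied in quasi-random hypergraphs is $\exp(\Theta(n))$.

## 1. Introduction

### Previous results

Cuckler and Kahn [CK] determined the number of Hamilton cycles and perfect matchings of a Dirac graph within a factor $\exp(o(n))$, in terms of entropy. Kwan, Safavi and Wang [KSW] reached the same precision for perfect matchings in hypergraphs above the Dirac threshold.

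For tight Hamilton cycles in $r$-graphs of minimum codegree $pn$ with $p>1/2$, Glock, Gould, Joos, Kühn and Osthus [G+] obtained the count within $\exp(O(n))$. Joos and Xie [JX] recently proved an entropy lower bound, sharp within $\exp(o(n))$ for nearly regular hypergraphs. It gives at least $(p-o(1))^nn!$ cycles, as conjectured by Ferber, Hardiman and Mond. For powers of cycles and factors, see [MP].

Estimates with error $1+o(1)$ are known in uniformity two. McCullagh [M] gave one for dense permanents, and Divoux and Wang [DW] used it to find the maximum number of Hamilton cycles in a tournament asymptotically. See also [Yi] for matchings in dense graphs and [EMM] for quasirandom Latin squares. We obtain this precision in every uniformity.

### The main theorem

Fix integers $1\le b\le r$ and a set $V$ of $n=bm$ vertices. An *ordered $r$-graph* $G$ is a set of $r$-tuples of distinct vertices, called edges. The *head* of an edge consists of its first $b$ entries. An edge $f$ *follows* $e$ if the last $r-b$ entries of $e$ are the first $r-b$ entries of $f$. Let $A(e,f)$ be the indicator of this relation.

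The *windows* of a sequence $(x_i)$ are the tuples $(x_{jb+1},\dots,x_{jb+r})$. A *$k$-step walk* is a sequence $x_1,\dots,x_{kb+r}$ whose windows are edges. A *cycle* is a sequence $(x_i)_{i\in\mathbb Z_s}$ of distinct vertices, with $b\mid s$, whose cyclic windows are edges. Let $N(G)$ be the number of cycles of length $n$, counted as sequences.

An ordinary $r$-graph is identified with the set of all orderings of its edges. For $b=1$ we then have $N(G)=2n\operatorname{ham}(G)$, where $\operatorname{ham}$ counts tight Hamilton cycles. For $b=r$ we have $N(G)=m!\,r!^m\operatorname{pm}(G)$, where $\operatorname{pm}$ counts perfect matchings.

Let $s\ge2r$ be a multiple of $b$, let $Lb\ge r$, and let $\gamma>0$. Call $G$ *$(s,L,\gamma)$-robust* if:

- **(R1)** For every vertex $v$ and independent uniform vertices $x_2,\dots,x_s$, the list $v,x_2,\dots,x_s$ can be rearranged into a cycle with probability at least $1-1/(6s)$.
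- **(R2)** $A^L(e,f)\ge\gamma n^{Lb-r}$ for all edges $e,f$.

Sampling hypotheses like (R1) appear in work of Lang [L], and (R2) is essentially the connectivity condition of Joos and Kühn [JK].

For $z\in\mathbb C^V$, let $z^e$ be the product of $z_v$ over the head of $e$, and let $D_z=\operatorname{diag}(z^e)$. For $\phi\in\mathbb R^V$, let $\lambda(\phi)$ be the Perron root of $D_{\exp\phi}A$, and put
$$F(\phi)=m\log\lambda(\phi)-\sum_v\phi_v .$$
This function is convex and is unchanged by adding a constant to $\phi$.

**Theorem 1.** Let $G$ be $(s,L,\gamma)$-robust, with $n$ large. Then $F$ has a minimizer, unique up to constants. Put $\operatorname{cap}(G)=\exp(\min F)$. Let $\Sigma$ be the Hessian of $F$ at the minimizer, and let $\det'\Sigma$ be its determinant on $\mathbf 1^\perp$. Then
$$\boxed{\,N(G)=\bigl(1+O(n^{-c})\bigr)\,\frac{n!}{n^n}\,\frac{\operatorname{cap}(G)}{\sqrt{\det'\Sigma}}\,}$$
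and $\det'\Sigma=\Theta(1)$. The constant $c>0$ and the implicit constants depend only on $r,s,L,\gamma$.

Here $\log\operatorname{cap}(G)$ is $m$ times the largest entropy rate of a stationary walk that visits all vertices equally often. The matrix $\Sigma$ is $m$ times the asymptotic covariance, per step, of its visit counts.

### Consequences

**Corollary 2.** Fix $\gamma>0$. The formula of Theorem 1 counts each of the following, subject to the obvious divisibility conditions.

1. Tight Hamilton cycles in $r$-graphs of minimum codegree at least $(1/2+\gamma)n$.
2. The $k$-th powers of Hamilton cycles in graphs of minimum degree at least $(k/(k+1)+\gamma)n$.
3. $R$-factors, for any fixed $k$-graph $R$, in $k$-graphs whose relative minimum $d$-degree exceeds the asymptotic threshold for an $R$-factor by $\gamma$. The threshold need not be known.

In case 1, minimum codegree $pn$ guarantees $\Omega(p^n(n-1)!)$ tight Hamilton cycles.

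For perfect matchings in $r$-graphs, case 3 reads
$$\operatorname{pm}(G)=\bigl(1+O(n^{-c})\bigr)\frac{r\,\exp\bigl(h(G)-(1-1/r)n\bigr)}{\sqrt{\det\sum_e x_e\mathbf 1_e\mathbf 1_e^{T}}},\tag{1}$$
where $x$ is the perfect fractional matching maximizing $\sum_e x_e\log(1/x_e)$, and $h(G)$ is this maximum.

Following Yuster [Y], let $H_r(n,p)$ be the maximum of $\operatorname{ham}(G)$ over $n$-vertex $r$-graphs of density $p$. Let $H_r(n,p,\epsilon)$ be the maximum over those in which every $\lfloor n/2\rfloor$-set has density $p\pm\epsilon$. Put $E(n,p)=p^n(n-1)!/2$.

Yuster's Problem 1.1 asks for estimates of $H_r(n,p,\epsilon)/E(n,p)$. His Problem 1.2 asks whether this ratio tends to infinity when $r=2$. He proved an upper bound $O(n^{1/2+1/(2p)})$ for $r=2$. He also proved lower bounds $\exp(n^{1/3-o(1)})$ for $r=3$ and $\exp(n^{1/2-o(1)})$ for $r\ge4$.

**Theorem 3.** Fix $p\in(0,1)$.

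(a) For all sufficiently small $\epsilon>0$,
$$1-o(1)\le \frac{H_2(n,p,\epsilon)}{E(n,p)}\le1+f_p(\epsilon)+o(1),$$
where $f_p(\epsilon)\to0$ as $\epsilon\to0$. Thus Problem 1.2 has a negative answer.

(b) If $p>1/2$, then
$$1-o(1)\le \frac{H_2(n,p)}{E(n,p)}\le \mathrm e^{-1}(2p-1)^{-p/(2-2p)}+o(1).$$
The upper bound is attained when $p=1-1/k$ for an integer $k\ge3$.

(c) If $p>1/2$ and $d=(p+o(1))n$ is an integer, then the least number of Hamilton cycles in a graph of minimum degree at least $d$ is
$$(1+o(1))\,\mathrm e^{1/p}\sqrt{2p-1}\,\Bigl(\frac dn\Bigr)^n\frac{(n-1)!}2 .$$

Part (b) corrects the lower bound $\Omega(\sqrt n)E(n,p)$ stated in [Y, Theorem 1.3], in the range $p>1/2$. The estimate for Turán graphs used there has a spurious factor $\sqrt n$. For instance, $\operatorname{ham}(K_{n/3,n/3,n/3})\sim3E(n,2/3)$. At $n=12$ the two sides are $463104$ and about $461479$.

**Theorem 4.** For fixed $r\ge3$, $p\in(0,1)$ and $\epsilon>0$,
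$$\max\Bigl\{p^{2/r},\Bigl(\frac{2p}{r!}\Bigr)^{\frac1{r-1}}\Bigr\}-o(1)\le\Bigl(\frac{H_r(n,p,\epsilon)}{n!}\Bigr)^{1/n}\le\Bigl(\frac{H_r(n,p)}{n!}\Bigr)^{1/n}\le p^{\frac1{r-1}}+o(1).$$
In particular $H_r(n,p,\epsilon)/E(n,p)=\exp(\Theta(n))$. The last inequality is an equality when $p=k^{1-r}$ for an integer $k\ge2$.

We leave open the order of $H_2(n,p)$ for $p\le1/2$, and the exact rates in Theorem 4 for general $p$.

### Method

We must extract the coefficient of $\prod_vz_v$ from a polynomial in $n$ variables. We first rescale by maximum entropy, as in [BH, CK], and take a weak regularity partition in the spirit of [FK]. The key step is an exact identity (Lemma 11). It expresses the coefficient through a Fourier integral of bounded dimension and an expectation over bounded independent complex variables. These variables can be controlled by concentration inequalities, and they behave like imaginary Gaussians. This produces the determinant.

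**Conventions.** In Sections 2–6, the constants $c,C>0$ and $\rho\in(0,1)$ depend only on $r,s,L,\gamma$ unless stated otherwise, and may change between occurrences. For $h\in\mathbb C^V$, the norms $\|h\|=\|h\|_2$ and $\|h\|_1$ use the uniform probability measure, while $|h|_2$ is the Euclidean norm. Entropy is denoted by $\mathbb H$.

## 2. The maximum-entropy walk

Call a random pair of edges $(e_0,e_1)$ *stationary* if $e_1$ follows $e_0$ and they have the same law. By (R2), the matrix $M=D_{\exp\phi}A$ is primitive. The variational principle for its Perron root states that
$$\log\lambda(\phi)=\max\Bigl\{\mathbb H(e_1\mid e_0)+\mathbb E\sum_{v\in\operatorname{head}(e_0)}\phi_v\Bigr\},\tag{2}$$
with the maximum taken over stationary pairs.

The maximum is attained by the Markov chain $P(e,f)=M(e,f)\psi(f)/(\lambda\psi(e))$, where $\psi$ is the right Perron vector. Let $\pi$ be its stationary law. Write the stationary chain as $e_k=(X_{kb+1},\dots,X_{kb+r})$, $k\in\mathbb Z$.

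**Lemma 5.** $F$ has a minimizer $\phi$ with $\sum\phi_v=0$ and $\|\phi\|_\infty\le C$. Its chain satisfies
$$\sum_{i=1}^b\mathbb P(X_i=v)=b/n\quad\text{for all }v,\tag{3}$$
$$P(e,f)\asymp n^{-b}A(e,f),\qquad P^L(e,f)\asymp\pi(f)\asymp n^{-r},\qquad \Bigl|\frac{P^k(e,f)}{\pi(f)}-1\Bigr|\le C\rho^k\quad(k\ge L).\tag{4}$$

*Proof.* Suppose $\sum\phi_v=0$. Take $x\in V^s$ uniformly, put $S=\sum_i\phi(x_i)$, and let $\mathcal A$ be the event that $x$ can be rearranged into a cycle. Jensen's inequality gives $\mathbb E|S|\ge\|\phi\|_1$, and (R1) gives $\mathbb E|S|1_{\mathcal A^c}\le\|\phi\|_1/6$. Hence
$$\mathbb E\bigl[1_{\mathcal A}(2+\operatorname{sgn}S)S\bigr]\ge\|\phi\|_1/2.$$
Sample $x$ with density proportional to $1_{\mathcal A}(2+\operatorname{sgn}S)$, rearrange it into a cycle, and take a uniformly random pair of consecutive windows. This pair is stationary and has point probabilities $O(n^{-r-b})$. So (2) gives
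$$\log\lambda(\phi)\ge b\log n-C+c\|\phi\|_1.$$
Since $\lambda(0)\le n^b$, a minimizer exists and has $\|\phi\|_1\le C$. Equation (3) is the condition $\nabla F=0$.

Put $w=\exp\phi$. A $2L$-step walk from $e$ to $f$ has $q=2Lb-r$ interior positions, outside its first and last windows. Given $e_0=e$ and $e_{2L}=f$, its probability is proportional to its *weight*, the product of $w$ over these positions.

By (R1), each vertex $v$ lies in at least $cn^{r-1}$ edges. Using these as the middle edge, (R2) gives at least $c_0n^{q-1}$ walks from $e$ to $f$ with $v$ in the interior. Let $Z=\{v:|\phi_v|>C_0\}$, with $C_0$ so large that $q^2|Z|\le c_0n/2$ and $qb|Z|\le n/2$. At least $c_0n^{q-1}/2$ of these walks avoid $Z$ at all their other interior positions. It follows that:

- the walks with $v$ in the interior have total weight at least $cw_vn^{q-1}$;
- the walks whose interior avoids $Z$ have total weight $\Theta(n^q)$, the lower bound coming from summing over $v\notin Z$.

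By (3), the interior avoids $Z$ with probability at least $1/2$. Averaging over $e,f$ therefore gives
$$qb/n\ge\mathbb P(v\text{ is in the interior})\ge cw_v/n,$$
so $w\le C$. Now the same probability is at most $Cw_v/n$, and by (3) it is at least $1/n$. Thus $w\ge c$.

All entries of $M^L$ are therefore $\Theta(n^{Lb-r})$. So $\lambda\asymp n^b$, and the entries of $\psi$ are comparable. This gives the first two parts of (4). Doeblin's inequality gives the third. ∎

From now on $P$ is this chain. By (2) and (3),
$$\log\operatorname{cap}(G)=m\max\mathbb H(e_1\mid e_0),\tag{5}$$
with the maximum taken over stationary pairs that satisfy (3).

Define $T_z=D_zP$, acting on $L^2(\pi)$, and $\Phi(z)=\operatorname{tr}T_z^m$. Expanding the trace gives
$$N(G)=\operatorname{cap}(G)\cdot\Bigl[\prod_vz_v\Bigr]\Phi(z).\tag{6}$$

## 3. A seminorm and a partition

For $k\ge1$, the law of the walk $(X_1,\dots,X_{kb+r})$ is
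$$\frac{\pi(e_0)\psi(e_k)}{\psi(e_0)\lambda^k}\prod_{i\le kb}w(x_i)\prod_{j=0}^k1[e_j\in G].$$
Its density with respect to the uniform measure is at most $C^k$.

Call a position $i$ *inner* if $r<i\le kb$. For inner $i$, the only factors involving $x_i$ are $w(x_i)$ and the indicators of the windows containing $i$. Write their product as $f_{i,y}(x_i)$, where $y\in V^{2r-2}$ lists the other coordinates at distance less than $r$ from $i$. This function is bounded and depends on $i$ only modulo $b$. Using uniform averages, define
$$[h]^2=\sum_{i\bmod b}\mathbb E_y\bigl|\mathbb E_x\,h(x)f_{i,y}(x)\bigr|^2 .$$
Then $[h]\le C\|h\|$.

Let $i$ be inner and let $Y$ be a function of the other coordinates. Averaging over $x_i$ first and applying Cauchy–Schwarz gives
$$|\mathbb E[h(X_i)Y]|\le C^k[h]\,\|Y\|_{L^2(\mathrm{uniform})}.\tag{7}$$
Functions of edges are always extended by zero to non-edges.

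If $y,z,z'\in\mathbb C^V$ have supremum norm at most $13$, then
$$\|T_y^r(T_z^k-T_{z'}^k)\|\le C^k[z-z'],\tag{8}$$
$$\|T_z^k-T_{z'}^k\|\le C^k\|z-z'\|\qquad(k\ge r).\tag{9}$$
To see this, test against functions of the first and last edges, which occupy disjoint positions, and change $z$ to $z'$ one position at a time. In (8) each changed position is inner, so (7) applies. For (9), use Cauchy–Schwarz.

Given a partition $V=V_1\cup\dots\cup V_K$, call a function constant on each part a *step function*. Let $Q$ be the orthogonal projection onto step functions.

**Lemma 6.** For every $\varepsilon>0$ there is a partition with all parts of size at least $c(\varepsilon)n$ such that $[h]\le\varepsilon\|h\|$ whenever $Qh=0$.

*Proof.* The form $[h]^2$ comes from a positive semidefinite operator on $L^2(V)$ with kernel bounded by $C$. It has at most $2C/\varepsilon^2$ eigenvalues above $\varepsilon^2/2$. Their unit eigenfunctions $\varphi_j$ are bounded by $2C/\varepsilon^2$.

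Partition $V$ by finely rounding the values of these functions, then merge all sufficiently small parts into the largest one. This makes $\sum_j\|(I-Q)\varphi_j\|^2$ as small as we like, with parts of linear size. For $Qh=0$ we have
$$[h]^2\le\Bigl(\varepsilon^2/2+C\sum_j\|(I-Q)\varphi_j\|^2\Bigr)\|h\|^2.\qquad∎$$

Fix such a partition. The small constant $\varepsilon$ will be chosen in Section 6. The constants $c,C,\rho$ do not depend on $\varepsilon$ or $K$.

**Lemma 7.** The entries of $B=\Sigma-I$ are $O(1/n)$. Moreover $\|B(I-Q)\|_{\rm op}\le\varepsilon_1$, where $\varepsilon_1\to0$ as $\varepsilon\to0$, uniformly in $n$.

*Proof.* The Hessian of $\log\lambda$ is the asymptotic covariance of the visit counts. By (3), this gives
$$h^TBh'=m\sum_{i=1}^b\Bigl(\sum_{j\ne i}\operatorname{Cov}\bigl(h(X_i),h'(X_j)\bigr)-\mathbb Eh(X_i)\,\mathbb Eh'(X_i)\Bigr).$$
By (4) and the density bound, for $j\ne i$ we have
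$$|\mathbb P(X_i=v,X_j=v')-\mathbb P(X_i=v)\mathbb P(X_j=v')|\le C\rho^{|i-j|}n^{-2}.$$
This proves the first claim. If $Qh=0$, then (7) also bounds each term by $C^{1+|i-j|}\varepsilon\|h\|\|h'\|$. So we may take $\varepsilon_1=C\sum_{k\ge0}\min(\rho^k,C^k\varepsilon)$. ∎

## 4. The transfer operators

Call $u\in\mathbb C^V$ *unimodular* if every $|u_v|=1$. For such $u$ put $d(u)=\min_{|\mu|=1}\|u-\mu\|$.

**Lemma 8.** For nonconstant unimodular $u$, the spectral radius of $T_u$ is at most $1-c\,d(u)^2$, and
$$\|T_u^k\|\le C\,d(u)^{-2}\bigl(1-c\,d(u)^2\bigr)^k.$$

*Proof.* The operator $T_u$ is a contraction. By the Neumann series and Cauchy's formula, it suffices to show that $\kappa:=\|(T_u-\mu)\alpha\|\ge c\,d(u)^2$ whenever $|\mu|=\|\alpha\|=1$.

Expanding the square gives
$$\mathbb E\,|u^{e_0}\alpha(e_1)-\mu\alpha(e_0)|^2\le2\kappa.\tag{10}$$
Thus $\mathbb E(|\alpha(e_0)|-|\alpha(e_L)|)^2\le C\kappa$. Since $P^L(e,f)\ge c\pi(f)$,
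$$\mathbb E_\pi(|\alpha|-1)^2\le2\operatorname{Var}_\pi|\alpha|\le C\kappa.\tag{11}$$

Take $x\in V^s$ uniformly, and on the event $\mathcal A$ rearrange it into a cycle. By (4), the distribution on $\mathcal A$ of each pair of consecutive windows is at most $C$ times that of $(e_0,e_1)$. Telescoping (10) around the cycle and using (11) gives
$$\mathbb E\,1_{\mathcal A}\Bigl|\prod_{i=1}^su(x_i)-\mu^{s/b}\Bigr|^2\le C\kappa.$$
Replace $x_1$ by an independent copy $x_1'$. Given $x_1,x_1'$, both lists can be rearranged with probability at least $1/2$, by (R1). Hence $\mathbb E|u(x_1)-u(x_1')|^2\le C\kappa$. The left side equals $2-2|\mathbb Eu|^2$, which is at least $2-2|\mathbb Eu|=d(u)^2$. ∎

Let $\mathcal D=\{z:\|z\|_\infty\le13,\ [z-1]\le\delta_0\}$, where $\delta_0$ is a small constant.

**Lemma 9.** For $z\in\mathcal D$, the operator $T_z$ has a simple eigenvalue $\Lambda(z)$, analytic in $z$, with $\Lambda(1)=1$ and $|\Lambda(z)|\asymp1$. Its spectral projection $\Pi_z$ satisfies $\|T_z^j(I-\Pi_z)\|\le C\rho^j$ for $j\ge0$.

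For $u,z\in\mathcal D$, the numbers $a_j=\operatorname{tr}(\Pi_uT_z^j)$ satisfy, for $j\ge r$,
$$a_j=\Lambda(u)^j+O(C^j[z-u]),\qquad a_{j+1}-\Lambda(z)a_j=O(\rho^j[z-u]^2).\tag{12}$$

*Proof.* Let $\Pi$ be the projection onto constants and let $S=T_z^r\Pi$. By (4) and (8),
$$\|T_z^{r+k}-S\|\le C\rho^k+C^k\delta_0,\qquad\operatorname{tr}S=1+O(\delta_0).$$
As $S$ has rank one, its resolvent is $x^{-1}(I+S/(x-\operatorname{tr}S))$. This is bounded outside the discs of radius $1/4$ about $0$ and $1$.

Choose $k$ large and then $\delta_0$ small. The resolvent of $T_z^{r+k}$ is then also bounded there, and exactly one of its eigenvalues, counted with multiplicity, lies in the disc about $1$. The corresponding projection $\Pi_z$ commutes with $T_z$, which defines $\Lambda(z)$. Cauchy's formula gives the decay estimate with $\rho^{r+k}=1/4$, while $|\Lambda(z)|^{r+k}\ge3/4$.

Put $\mu=\Lambda(u)$, $\beta=[z-u]$ and $R=I-\Pi_z$. By (8),
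$$\Pi_u(T_z^j-\mu^j)=\mu^{-r}\Pi_uT_u^r(T_z^j-T_u^j)=O(C^j\beta),$$
$$(T_z-\mu)T_z^r\Pi_u=T_z^r(T_z-T_u)\Pi_u=O(\beta).$$
The first line proves the first part of (12).

Since $|\mu|/\rho\ge3^{1/(r+k)}$, the operator $T_z-\mu$ has a bounded inverse on the range of $R$. Hence $\Pi_uR=O(\beta)$ and $RT_z^r\Pi_u=O(\beta)$. Finally,
$$a_{j+1}-\Lambda(z)a_j=\operatorname{tr}\bigl(\Pi_uR\cdot(T_z-\Lambda(z))T_z^{j-r}R\cdot RT_z^r\Pi_u\bigr)=O(\rho^j\beta^2),$$
because the operator inside the trace has rank at most one. ∎

For positive $z$ near $1$ we have $\Lambda(z)=\lambda(\phi+\log z)/\lambda(\phi)$. The second-order Taylor polynomial of $m\log\Lambda(1+h)$ is therefore
$$\sum_vh_v+\tfrac12h^TBh.\tag{13}$$
Apply Lemma 8 to $u=\exp(\mathrm ix\theta)$ and let $x\to0$. This gives
$$\theta^T\Sigma\theta\ge c|\theta|_2^2\quad\text{for real }\theta\perp\mathbf 1.\tag{14}$$
So the minimizer of $F$ is unique up to constants. Lemma 7 gives $\operatorname{tr}B=O(1)$ and $\operatorname{tr}B^2=O(1)$, and with (14) this shows $\det'\Sigma\asymp1$.

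A *$j$-form* is a map
$$U(h_1,\dots,h_j)=\mathbb E_{x\in V^j}\,\kappa(x)\prod_ih_i(x_i).$$
We call $\kappa$ its *kernel* and $\sup\{|U(h_1,\dots,h_j)|:\|h_i\|\le1\}$ its *norm*. Write $U(h)=U(h,\dots,h)$.

**Lemma 10.** Let $u\in\mathcal D$ be unimodular. There are at most $C$ forms $U_I$, of degrees between $2$ and $C$, with kernels bounded by $C$ and
$$|U_I(h_1,\dots,h_j)|\le C[h_1]\prod_{i>1}\|h_i\|,$$
such that whenever $z=u+\zeta\in\mathcal D$ and $\sum\zeta_v=0$,
$$|\Lambda(z)-\Lambda(u)|\le C\|u-1\|[\zeta]+C[\zeta]^2+\sum_I|U_I(\zeta)|.$$

*Proof.* Put $\mu=\Lambda(u)$. By (12) with $j=r$,
$$\Lambda(z)-\mu=\mu^{-r}(a_{r+1}-\mu a_r)+O([\zeta]^2)=\mu^{-2r}\operatorname{tr}\bigl(\Pi_uT_u^rT_z^r(T_z-T_u)\bigr)+O([\zeta]^2).$$
Write $\Pi_u(e,f)=\kappa_u(e,f)\pi(f)$. The identity $\Pi_u=\mu^{-2L}T_u^L\Pi_uT_u^L$ and (4) show that $\kappa_u$ is bounded. By (9) and the resolvent formula, $\|\Pi_u-\Pi\|\le C\|u-1\|$. This difference has rank at most two, so $\|\kappa_u-1\|_{L^2(\pi\times\pi)}\le C\|u-1\|$. Also $|\mu-1|\le C\|u-1\|$, by (12) for the pair $1,u$.

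Expand the trace term in $\zeta$. It becomes
$$\sum_I\mathbb E\Bigl[Y_I\prod_{i\in I}\zeta(X_i)\Bigr],\qquad Y_I=\mu^{-2r}\kappa_u(e_{2r+1},e_0)\prod_{i\le(2r+1)b,\ i\notin I}u(X_i).$$
Here $I$ runs over the subsets of $(rb,(2r+1)b]$ that meet the last $b$ positions of this interval. All positions in $I$ are inner.

The terms with $|I|\ge2$ are the forms $U_I$, and (7) gives their bound. For the singletons, (3) gives $\sum_i\mathbb E\zeta(X_i)=0$. Their total is therefore $\sum_i\mathbb E[(Y_{\{i\}}-1)\zeta(X_i)]$, which is $O(\|u-1\|[\zeta])$ by (7). ∎

## 5. An exact identity

Let $\xi_v$, $v\in V$, be independent copies of $2\exp(\mathrm i\vartheta)$, where $\vartheta$ has density $(1+\cos\vartheta)/2\pi$. Then
$$\mathbb E\xi_v=1,\qquad\mathbb E\xi_v^k=0\quad(k\ge2).$$
Put $\omega=\xi-1$ and $\eta=(I-Q)\xi=(I-Q)\omega$. Thus $\mathbb E\omega_v=0$, $\mathbb E\omega_v^2=-1$, $|\omega_v|\le3$ and $|\eta_v|\le4$.

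Identify $t\in\mathbb C^K$ with a step function, and multiply functions pointwise. Let $du$ be Haar probability measure on the unimodular step functions. Define the polynomial
$$g(t)=\sum_{j\in\mathbb Z_{\ge0}^K}g_jt^j=\int\mathbb E_\xi\,\Phi\bigl(u(1+t\eta)\bigr)\prod_vu_v^{-1}\,du.$$

**Lemma 11.** With $n_a=|V_a|$,
$$\Bigl[\prod_vz_v\Bigr]\Phi=\sum_jg_j\prod_{a=1}^K\frac{(n_a-j_a)!}{n_a^{\,n_a-j_a}},$$
and only indices with all $j_a\le n_a$ occur.

*Proof.* The integral selects the part $\Phi_0$ of $\Phi$ that is homogeneous of degree $n_a$ in the variables of $V_a$, for each $a$. Write $\Phi_0(1+h)=\sum_jp_j(h)$, where $p_j$ has multidegree $j$. Then $g_j=\mathbb Ep_j(\eta)$.

Let $\sigma_a$ be the average of $\xi$ on $V_a$. By the moments of $\xi$ and homogeneity,
$$\Bigl[\prod_vz_v\Bigr]\Phi=\mathbb E\Phi_0(\xi)=\mathbb E\Phi_0(Q\xi+\eta)=\sum_j\mathbb E\Bigl[p_j(\eta)\prod_a\sigma_a^{n_a-j_a}\Bigr].$$
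Now $p_j(\eta)$ has multidegree $j$ in $\xi$. For a monomial of this multidegree, multiplication by $\prod_a\sigma_a^{n_a-j_a}$ multiplies its expectation by $\prod_a(n_a-j_a)!/n_a^{n_a-j_a}$. Indeed, both expectations vanish unless the monomial is squarefree, and in that case each missing variable must be supplied exactly once. ∎

**Lemma 12.** Let $U$ be a $j$-form with kernel bounded by $M$.

(a) $(\mathbb E|U(\omega)|^2)^{1/2}\le M(9\sqrt{j/n})^j$.

(b) If $j\ge2$ and the norm of $U$ is sufficiently small in terms of $j$, then $\mathbb E\exp(n|U(\omega)|)\le C(j,M)$.

Both statements remain true if some arguments of $U$ are conjugated. For $j=2$, part (b) remains true if some coordinates of $\omega$ are replaced by $0$, or by $\mathrm i$ times independent standard Gaussians.

*Proof.* (a) A term of $\mathbb E|U(\omega)|^2$ vanishes unless each of its $2j$ indices occurs at least twice. In that case at least $j$ indices repeat an earlier one. The proportion of such terms is at most $\binom{2j}j(2j/n)^j$, and each is at most $9^jM^2$.

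(b) Terms with a repeated index contribute $O_{j,M}(1)$ to $nU(\omega)$. In the Gaussian variant they contribute at most $Mn^{-1}\sum|\omega_v|^2$, whose fixed exponential moments are bounded for large $n$.

The remaining part of $U(\omega)$ is the average of $j^jU(\omega1_{S_1},\dots,\omega1_{S_j})$ over uniformly random partitions $V=S_1\cup\dots\cup S_j$. By Jensen's inequality we may fix this partition. Condition on $\omega$ outside $S_1\cup S_2$. After multiplying by $n$, we have a bilinear form in two independent vectors. Its matrix has Frobenius norm $O_{j,M}(1)$ and small operator norm $\nu$. The Hanson–Wright inequality [RV], applied to real and imaginary parts, bounds its tail at $x$ by
$$C\exp\bigl(-c\min(x^2/C(j,M),\,x/\nu)\bigr).$$
This suffices when $\nu$ is small. ∎

## 6. Proof of Theorem 1

**Lemma 13.** If $\varepsilon$ is small enough, then for all unimodular step functions $u$ and all $t$ with $\|t\|_\infty\le3$,
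$$\mathbb E_\xi\bigl|\Phi(u(1+t\eta))\bigr|^2\le C(\varepsilon)\exp\bigl(-c(\varepsilon)\,n\,d(u)^2\bigr).$$

*Proof.* By homogeneity we may rotate $u$ so that $\|u-1\|=d(u)$. Put $\zeta=ut\eta$ and $z=u+\zeta$. Then $\|z\|_\infty\le13$ and $Q\zeta=0$, so $[\zeta]\le12\varepsilon$. Fix $\delta>0$ such that $d(u)\le\delta$ implies $[u-1]\le\delta_0/2$.

Suppose $d(u)>\delta$. By (8),
$$\|T_z^{r+k}\|\le C\|T_u^k\|+C^k\varepsilon.$$
By Lemma 8 this is at most $1/2$, if we choose $k$ large in terms of $\delta$ and then $\varepsilon$ small. So $|\Phi(z)|\le n^r\|T_z^m\|$ is exponentially small.

Suppose $d(u)\le\delta$. For small $\varepsilon$ we have $u,z\in\mathcal D$, and
$$\Phi(z)=\Lambda(z)^m+O(n^r\rho^m).\tag{15}$$
Lemmas 8 and 10, with the AM–GM inequality, give
$$|\Lambda(z)|\le1-c\,d(u)^2+C[\zeta]^2+\sum_I|U_I(\zeta)|.$$
Substitute $\zeta=ut(I-Q)\omega$. Then $[\zeta]^2$ and the $U_I(\zeta)$ become forms in $\omega$ and its conjugate. Their kernels are bounded by $C$, because $I-Q$ has norm at most $2$ on $L^\infty$. Their norms are at most $C\varepsilon$, by Lemma 6.

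None of these constants depends on the partition. For small $\varepsilon$, Hölder's inequality and Lemma 12(b) therefore give $\mathbb E|\Lambda(z)|^{2m}\le C\exp(-cn\,d(u)^2)$. ∎

Let $\mathcal H$ be the $(K-1)$-dimensional space of real step functions with sum zero. For $\theta\in\mathcal H$ put
$$\Psi(\theta,\omega)=-\tfrac12|\theta|_2^2+\tfrac12(\mathrm i\theta+\eta)^TB(\mathrm i\theta+\eta)=-\tfrac12\theta^T\Sigma\theta+\ell^T\omega+\tfrac12\omega^TB'\omega,$$
where $\ell=\mathrm i(I-Q)B\theta$ and $B'=(I-Q)B(I-Q)$.

By Lemma 7, $|\ell|_2\le\varepsilon_1|\theta|_2$, the entries of $B'$ are $O(1/n)$, and $\|B'\|_{\rm op}\le\varepsilon_1$. Apply (14) to the first term of $\Psi$, the subgaussian moment bound to the second, and Lemma 12(b) to the third. For small $\varepsilon$, Cauchy–Schwarz then gives
$$\mathbb E|\exp\Psi(\theta,\omega)|^2\le C\exp(-c|\theta|_2^2).\tag{16}$$
This also holds with the replacements allowed in Lemma 12.

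Fix $\varepsilon$ small enough for Lemma 13 and (16). From now on constants may depend on it. Let $Z$ be a standard real Gaussian vector in $\mathbb R^V$.

**Lemma 14.** Uniformly for $\theta\in\mathcal H$ with $|\theta|_2\le\log n$,
$$\mathbb E_\xi\,\Phi\bigl(\exp(\mathrm i\theta)(1+\eta)\bigr)=\mathbb E\exp\Psi(\theta,\mathrm iZ)+O(n^{-c}).$$

*Proof.* Put $\tau=n^{-1/2}\log^2n$, so that $\|\theta\|_\infty\le\tau$. Let $u=\exp(\mathrm i\theta)$ and $h=(u-1)+u\eta$.

*Step 1: quadratic approximation.* Apply (12) to the pair $1,\,1+h$. Here
$$a_j=\mathbb E_X\prod_{i\le jb}(1+h(X_i)).$$
Its part of degree $l$ in $h$ is an $l$-form with kernel bounded by $C^j$. Expand multilinearly in $u-1$ and $u\eta$. By Lemma 12(a), this part has $L^2(\xi)$-norm at most $C^j\tau^l$, provided $j\le\log n$. Similarly $\mathbb E[h]^2\le C\tau^2$.

Take $j=\lfloor c_1\log n\rfloor$, with $c_1>0$ so small that $C^{j+1}\le n^{0.01}$. By Markov's inequality, the following hold with probability $1-O(n^{-c})$:

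- $n\rho^j[h]^2\le n^{-c}$;
- in both $a_j$ and $a_{j+1}$, the parts of degree one, two, and at least three have moduli at most $n^{-0.45}$, $n^{-0.9}$ and $n^{-1.35}$, respectively.

On this event, (12) gives
$$\log\Lambda(1+h)=\log(a_{j+1}/a_j)+O(\rho^j[h]^2),$$
and $\log(a_{j+1}/a_j)$ is within $O(n^{-1.35})$ of its second-order Taylor polynomial. Applying (12) to $1+xh$ and letting $x\to0$ shows that this polynomial differs from that of $\log\Lambda(1+h)$ by $O(\rho^j[h]^2)$. By (13),
$$m\log\Lambda(1+h)=\sum_vh_v+\tfrac12h^TBh+O(n^{-c}).$$

Since $\sum u_v\eta_v=0$, we have $\sum h_v=-|\theta|_2^2/2+O(n\tau^3)$. Also
$$h-(\mathrm i\theta+\eta)=(u-1-\mathrm i\theta)+(u-1)\eta.$$
By Lemma 12(a), replacing $h$ by $\mathrm i\theta+\eta$ in $h^TBh$ therefore causes an error of $L^2$-norm $O(n\tau^3)$.

Thus $m\log\Lambda(1+h)=\Psi(\theta,\omega)+O(n^{-c})$ with probability $1-O(n^{-c})$. On the exceptional event, use Cauchy–Schwarz with Lemma 13 and (16). Together with (15), this gives
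$$\mathbb E\Phi(1+h)=\mathbb E\exp\Psi(\theta,\omega)+O(n^{-c}).$$

*Step 2: Lindeberg replacement.* Replace the $\omega_v$ by $\mathrm iZ_v$ one at a time. As a function of the current coordinate $x$, write
$$\Psi=\Psi_v+Y_vx+\tfrac12B'_{vv}x^2.$$
Both laws for $x$ have mean $0$ and second moment $-1$. By Taylor expansion, the two conditional expectations of $\exp\Psi$ differ by at most
$$C|\exp\Psi_v|\,(|Y_v|^3+n^{-3/2})\exp(C|Y_v|^2).$$
Here $Y_v$ is $\ell_v=O(\tau)$ plus a centered subgaussian variable of scale $O(n^{-1/2})$. By (16) and Cauchy–Schwarz, each replacement costs $O(\tau^3)$. The total is $O(n\tau^3)$. ∎

We can now finish the proof. Since all parts have linear size, Lemma 13 gives $|g(t)|\le Cn^{-(K-1)/2}$ for $\|t\|_\infty\le3$. Cauchy's estimate then gives
$$|g_j|\le C\,3^{-\sum j_a}\,n^{-(K-1)/2}.$$
For integers $0\le k\le N$ with $N\ge1$,
$$0\le\log\frac{N^k(N-k)!}{N!}\le-N\int_0^{k/N}\log(1-x)\,dx\le\frac{k^2}N\le k.$$
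So the weight of $g_j$ in Lemma 11, divided by $\prod_an_a!/n_a^{n_a}$, differs from $1$ by at most $(\sum j_a^2/n_a)\exp(\sum j_a)$. Because $\mathrm e<3$, summing over $j$ yields
$$\Bigl[\prod_vz_v\Bigr]\Phi=\prod_a\frac{n_a!}{n_a^{n_a}}\,\Bigl(g(1)+O(n^{-(K+1)/2})\Bigr).\tag{17}$$

The integrand defining $g(1)$ is invariant under rotating $u$ by a constant. Write $u=\exp(\mathrm i(\vartheta+\theta))$ with $\theta\in\mathcal H$, and integrate out the constant $\vartheta$. Haar measure becomes, locally,
$$(2\pi)^{-(K-1)}\Bigl(n\Big/\prod_an_a\Bigr)^{1/2}d\theta,$$
where $d\theta$ is Euclidean measure on $\mathcal H$. Those $u$ not represented with $|\theta|_2\le\log n$ have $n\,d(u)^2\ge c\log^2n$, so they are negligible by Lemma 13.

Combining (16), (17), Lemma 14 and Stirling's formula,
$$\frac{n^n}{n!}\Bigl[\prod_vz_v\Bigr]\Phi=(2\pi)^{-(K-1)/2}\int_{\mathcal H}\mathbb E\exp\Psi(\theta,\mathrm iZ)\,d\theta+O(n^{-c}).$$
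Put $x=\theta+(I-Q)Z$. Then $\Psi(\theta,\mathrm iZ)=-\frac12|\theta|_2^2-\frac12x^TBx$. Since $\mathcal H\oplus\ker Q=\mathbf 1^\perp$, the main term equals
$$(2\pi)^{-(n-1)/2}\int_{\mathbf 1^\perp}\exp\bigl(-\tfrac12x^T\Sigma x\bigr)\,dx=(\det{}'\Sigma)^{-1/2}.$$
This is $\Theta(1)$, so (6) proves Theorem 1. ∎

## 7. Proof of Corollary 2

In case 1 take $b=1$. In case 2 take $b=1$, and let the edges be the ordered $(k+1)$-cliques. In case 3 take $b=r=|V(R)|$, and let the edges be the embeddings of $R$.

By the bounded differences inequality, a random $s$-set containing a given vertex inherits the degree condition, with $\gamma/2$ in place of $\gamma$, with probability $1-\exp(-\Omega(s))-o(1)$. For large fixed $s$, this gives (R1):

- in case 1, by Dirac's theorem and its hypergraph version due to Rödl, Ruciński and Szemerédi [RRS];
- in case 2, by the Pósa–Seymour theorem of Komlós, Sárközy and Szemerédi [KSS];
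- in case 3, by the definition of the threshold.

Condition (R2) is trivial in case 3, with $L=1$. In case 1 it is the connecting lemma of [JK, Section 2], with $L=r^2-r+1$. In case 2, [DRRS, Lemma 4.1] joins any two disjoint ordered $k$-cliques by $\Omega(n^\ell)$ walks with $\ell=(k+1)(2^{k+1}-2)$ internal vertices. First taking $k$ greedy steps ensures disjointness, and (R2) follows.

For perfect matchings, (5) shows that $\pi$ gives each ordering of $e$ mass $x_e/(m\,r!)$. Hence $\operatorname{cap}(G)=(m\,r!)^m\exp h(G)$. Put $\Gamma=\sum_ex_e\mathbf 1_e\mathbf 1_e^T$. Then $\Sigma=\Gamma-(r/n)\mathbf 1\mathbf 1^T$ and $\Gamma\mathbf 1=r\mathbf 1$, so $\det'\Sigma=\det\Gamma/r$. Stirling's formula gives (1).

Finally, suppose the minimum codegree is $pn$, with $p\ge1/2+\gamma$. By [KSW, Theorem 6.1], some perfect fractional matching has entropy at least $\frac nr\log\bigl(p\binom n{r-1}\bigr)$. As in [JX], sample an edge from it and order the edge randomly. The resulting tuple has uniform vertex marginals and entropy at least $\log\bigl(pn\cdot n!/(n-r+1)!\bigr)$. So $\mathbb H(X_r\mid X_1,\dots,X_{r-1})\ge\log(pn)$. Its Markov extension is stationary, and (5) with $b=1$ gives $\operatorname{cap}(G)\ge(pn)^n$. Theorem 1 now gives $\operatorname{ham}(G)=\Omega(p^n(n-1)!)$. ∎

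## 8. Proof of Theorem 3

### The formula for graphs

Take $r=2$ and $b=1$. In this section $A$ denotes the adjacency matrix, $J$ the all-ones matrix and $d_v$ the degree of $v$.

For robust $G$, the process $(X_i)$ is a reversible Markov chain with uniform stationary law. Its transition matrix has the form $W_{uv}=y_uy_vA_{uv}$, and its entries are $O(1/n)$. By (4), its nontrivial eigenvalues $\mu_2,\dots,\mu_n$ are bounded away from $\pm1$. Also $\sum\mu_i=-1$ and $\sum\mu_i^2=O(1)$.

By (5) and the covariance formula,
$$\operatorname{cap}(G)=\prod_vy_v^{-2},\qquad\Sigma=(I+W)(I-W)^{-1}\ \text{ on }\mathbf 1^\perp.$$
Put $\chi(x)=\operatorname{artanh}x-x=x^3/3+x^5/5+\cdots$ and $\bar d=p(n-1)$. Theorem 1 becomes
$$\frac{\operatorname{ham}(G)}{E(n,p)}=(1+o(1))\,\frac{\operatorname{cap}(G)}{\bar d^{\,n}}\,\exp\Bigl(-\sum_{i\ge2}\chi(\mu_i)\Bigr).\tag{18}$$

Call $G$ *almost regular* if all but $o(n)$ degrees are $(p+o(1))n$. The quantity $\log\prod d_v-\log\operatorname{cap}(G)$ is the sum of the relative entropies of the rows of $W$ with respect to the uniform laws on neighbourhoods. Thus $\operatorname{cap}(G)\le\prod d_v$.

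If $G$ is almost regular and $\operatorname{cap}(G)\ge\exp(-o(n))\prod d_v$, Pinsker's inequality gives $\sum_{u,v}|W_{uv}-A_{uv}/(pn)|=o(n)$. Since all entries are $O(1/n)$,
$$\|W-A/(pn)\|_F=o(1).\tag{19}$$

Put $q=1/p-1$. The matrix $J/(pn)-W$ has eigenvalues $q,-\mu_2,\dots,-\mu_n$. Under (19) it is within $o(1)$, in Frobenius norm, of the nonnegative matrix $(J-A)/(pn)$. All but $o(n)$ row sums of the latter are $q+o(1)$. Consequently
$$|\mu_i|\le q+o(1),\qquad\sum_{i\ge2}\mu_i^2=q+o(1),\qquad\sum_{i\ge2}\mu_i^k\le q^k+o(1)\quad\text{for fixed odd }k\ge3.\tag{20}$$

### Two classes of robust graphs

Let $\alpha=p/100$, and suppose $G$ has minimum degree at least $\alpha n$. Then $G$ is robust, with parameters depending only on $p$, in each of the following cases.

*(i) $\|A-pJ\|_{\rm op}\le\epsilon_0n$, for a small constant $\epsilon_0=\epsilon_0(p)$.* Any two neighbourhoods are joined by $\Omega(n^2)$ edges, which gives (R2). For (R1), use concentration of the degrees and of the 4-cycle density of $A-pJ$. With probability $1-\exp(-\Omega(s))-o(1)$, the sample has minimum degree at least $\alpha s/2$ and satisfies the spectral bound with $2\epsilon_0s$. Any two disjoint sets of size at least $\alpha s/10$ in the sample are then joined by an edge. So its connectivity is at least $0.4\alpha s$, which exceeds its independence number. It is Hamiltonian by the Chvátal–Erdős theorem.

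*(ii) $p>1/2$ and $G$ is almost regular.* Two vertices of typical degree have $\Omega(n)$ common neighbours. So any two vertices are joined by $\Omega(n^3)$ walks of length four, which gives (R2). With probability $1-\exp(-\Omega(s))-o(1)$, the vertices $x_2,\dots,x_s$ span a graph of minimum degree above $s/2$ and include two neighbours of $v$. This graph is Hamilton-connected by Ore's theorem, which gives (R1).

### Upper bounds in (a) and (b)

We may assume $\operatorname{ham}(G)\ge E(n,p)/2$. Brégman's theorem gives
$$\operatorname{ham}(G)\le\prod_v(d_v!)^{1/d_v}\le\prod_v\frac{d_v+\sqrt n}{\mathrm e}.$$
As the average degree is $\bar d$, strict concavity of the logarithm forces $G$ to be almost regular.

Let $t=o(n)$ be the number of vertices of degree below $\alpha n$. Join each to $\lceil\alpha n\rceil$ new neighbours among the other $n-t$ vertices, obtaining $G'$. Put $x_v=d_{G'}(v)/\bar d$. Then $\sum(x_v-1)\le0.03t$, and the $t$ low-degree vertices have $x_v\le0.03$. Since $x\mathrm e^{1-x}\le1$,
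$$\prod_vx_v=\mathrm e^{\sum(x_v-1)}\prod_vx_v\mathrm e^{1-x_v}\le(0.03\,\mathrm e^{1.03})^t\le1.$$

In (a), the Chung–Graham–Wilson theorem [CGW] gives $\|A-pJ\|_{\rm op}\le(\epsilon'+o(1))n$ for $G$, and hence for $G'$, where $\epsilon'\to0$ with $\epsilon$. So $G'$ is robust by (i). In (b), it is robust by (ii).

Thus $\operatorname{cap}(G')\le\prod d_{G'}(v)\le\bar d^{\,n}$. On the other hand, $\operatorname{ham}(G')\ge E(n,p)/2$ and (18) give $\operatorname{cap}(G')\ge c\bar d^{\,n}$. So (19) and (20) hold for $G'$.

In (a), (19) gives $|\mu_i|\le\epsilon'/p+o(1)$, and therefore $\sum|\chi(\mu_i)|=O_p(\epsilon')+o(1)$. In (b), the function $\chi(x)/x^2$ increases on $(0,1)$, so (20) gives
$$-\sum\chi(\mu_i)\le\chi(q)/q+o(1),\qquad\text{where}\quad\exp(\chi(q)/q)=\mathrm e^{-1}(2p-1)^{-p/(2-2p)}.$$
Both upper bounds follow from (18) and $\operatorname{ham}(G)\le\operatorname{ham}(G')$.

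### Lower bounds in (a) and (b)

Take a robust $d$-regular graph with $\bar d\le d\le\bar d+O(1)$. It has $W=A/d$ and capacity $d^n$. Delete $O(n)$ random edges to reach density exactly $p$. Each Hamilton cycle survives with probability $(1+o(1))(\bar d/d)^n$. By (18), some outcome has at least $(1-o(1))E(n,p)\exp(-\sum\chi(\mu_i))$ Hamilton cycles.

A random circulant graph of even degree $d$ has $\max|\mu_i|=o(1)$ with high probability. It is quasi-random, and gives the ratio $1-o(1)$.

For $p=1-1/k$, split $V$ into $k$ nearly equal parts. Place on each part a regular graph of a common even degree $n/k-O(1)$, and take the complement. The result differs from the Turán graph in $O(n)$ edges. It has $k-1=1/q$ eigenvalues $\mu_i=-q+o(1)$, and the others are $o(1)$. This attains the upper bound in (b).

### Part (c)

A graph of minimum degree at least $d$ is robust by Corollary 2. We use the entropy bound of Cuckler and Kahn, keeping track of near-equality.

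Let $y_*=\max y_v$, and let $\sigma$ be the mean of the $d$ smallest $y_v$. The row sums of $W$ give $d\sigma y_*\le1$. Also $\prod y_v\le\sigma^dy_*^{n-d}$. Hence
$$\operatorname{cap}(G)\ge(\sigma y_*)^{-n}(y_*/\sigma)^{2d-n}\ge d^n.$$
For the lower bound in (c), (18) lets us assume $\operatorname{cap}(G)=O(d^n)$. Then $\sigma$ and $y_*$, and hence all but $o(n)$ of the $y_v$, equal $(1+o(1))d^{-1/2}$. The row sums now show that $G$ is almost regular. So (20) holds and gives $\sum\chi(\mu_i)\le\chi(q)+o(1)$. Since $\exp(1-\chi(q))=\mathrm e^{1/p}\sqrt{2p-1}$, (18) proves the lower bound.

For even $n$, equality is attained by the complement of an $(n-1-d)$-regular bipartite graph. For odd $n$, take such a bipartite graph on $n-1$ vertices. Delete a matching of size $\lfloor(n-1-d)/2\rfloor$, join its endpoints to a new vertex, and take the complement. In both cases
$$d^n\le\operatorname{cap}(G)\le\prod d_v=(1+o(1))d^n.$$
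The complement has vanishing odd-cycle densities, so the last inequality in (20) is an equality. ∎

## 9. Proof of Theorem 4

*Upper bound.* Let $G$ have density $p$. Fix $\delta>0$, and let $G'$ be the union of $G$ with the binomial random $r$-graph $G_r(n,\delta)$. We first check that $G'$ is robust with high probability.

Dudek and Frieze [DF] proved that $G_r(s,q)$ has a tight Hamilton cycle with high probability when $qs\to\infty$. The hypergraph $G_r(s,\delta)$ contains a union of $\lceil\sqrt s\rceil$ independent copies with $q=\delta/\lceil\sqrt s\rceil$. So for large $s$ it is Hamiltonian with probability at least $1-1/(7s)$.

Also, any two $r$-tuples are connected through $r-1$ new vertices, using random edges for the intermediate windows, in $\Omega(n^{r-1})$ ways in expectation. By bounded differences, the proportions relevant to (R1) and (R2) deviate from their means by a fixed amount with probability $\exp(-\Omega(n))$. A union bound gives robustness.

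Fix a robust outcome of density at most $p+2\delta$. Its maximum-entropy walk has uniform vertex marginals. Since conditioning reduces entropy, stationarity gives
$$\log n+(r-1)\,\mathbb H(e_1\mid e_0)\le\mathbb H(X_1,\dots,X_r)\le\log\bigl((p+2\delta)n^r\bigr).$$
By (5) and Theorem 1, $\operatorname{ham}(G)\le C(\delta)(p+2\delta)^{n/(r-1)}n!$. Now let $\delta\to0$.

*Lower bounds.* Fix $\delta$ small in terms of $p,r,\epsilon$, and take a binomial random graph $G_2(n,q)$. Declare an $r$-set to be an edge according to one of the two rules below. In each case choose $q$ so that the edge probability is $p'=p-2\delta$.

- **The set spans a clique.** Then $p'=q^{\binom r2}$. A given cyclic order is a tight Hamilton cycle with probability $q^{(r-1)n}=p'^{\,2n/r}$.
- **The set contains a spanning path.** Then $p'\le r!\,q^{r-1}/2$. A given cyclic order is a tight Hamilton cycle with probability at least $q^n\ge(2p'/r!)^{n/(r-1)}$.

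By bounded differences, all sets of at least $\lfloor n/2\rfloor$ vertices have density $p'\pm\delta$, except with probability $\exp(-\Omega(n^2))$. Since $\operatorname{ham}\le n!$, the exceptional event contributes negligibly to the expected count. So some outcome has these densities and at least half the expected number of cycles.

Add at most $3\delta\binom nr$ edges to reach density exactly $p$. Every $\lfloor n/2\rfloor$-set then has density $p\pm\epsilon$. Letting $\delta\to0$ proves both lower bounds.

*Equality for $p=k^{1-r}$.* The disjoint union of $k$ nearly equal complete $r$-graphs has $p\binom nr-\Omega(n^{r-1})$ edges. Fix disjoint initial and final $(r-1)$-tuples in each part. Add the $k(r-1)$ edges that join these tuples cyclically, then add arbitrary edges to reach density $p$. Ordering the remaining vertices freely within each part gives $n^{-O(1)}k^{-n}n!$ tight Hamilton cycles. ∎
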